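\documentclass[12pt,letterpaper]{amsart}
\usepackage{geometry,mathpazo}
\usepackage{amsmath,amssymb,amsfonts,amsthm}
\usepackage{url,setspace}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{question}{Question}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\zb}{\overline{z}}
\newcommand{\D}{\Omega}
\newcommand{\Dc}{\overline{\Omega}}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\Sch}{\mathcal{S}}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\dist}{dist}
\usepackage{hyperref}
\title[Commutators and the $\dbar$-Neumann operator in every degree]
{Commutators of the Bergman projection determine compactness of the
$\dbar$-Neumann operator in every degree}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
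We prove that on every bounded pseudoconvex domain in $\C^n$, $n\geq 2$, the
$\dbar$-Neumann operator $N_{0,1}$ is compact if and only if the commutators
$[P,\zb_j]$, $1\leq j\leq n$, are compact on the Bergman space. This answers a
question of D'Angelo and of Fu and Straube. The same holds in every degree, even
if the commutators are tested only on forms with holomorphic coefficients, and
there is a version for a single symbol. We also prove that the norm, the
essential norm, and every Schatten norm of $N_{p,q+1}^{1/2}$ are comparable to
those of the commutators $[P_{p,q},\zb_j]$, with constants independent of the
domain.
\end{abstract}

\maketitle

In this paper we show that the commutators of the Bergman projection with the
conjugate coordinates decide whether the $\dbar$-Neumann operator of a bounded
pseudoconvex domain is compact. \c{C}elik and \c{S}ahuto\u{g}lu
\cite[Theorem 1]{CS14} proved this for commutators on $\dbar$-closed
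$(p,q)$-forms with $q\geq 1$ and left the case of functions open. Theorem
\ref{Thm1} settles that case, and it weakens their hypothesis when $q\geq 1$.
No regularity of the boundary is assumed.

Compactness of $N_{0,1}$ implies compactness of the commutators $[P,\phi]$ of the
Bergman projection with functions continuous on the closure of the domain; see
Catlin and D'Angelo \cite{CD97} and \cite[Proposition 4.1]{StraubeBook}. On the
Bergman space, $-[P,\phi]$ is the Hankel operator with symbol $\phi$. D'Angelo
(see \cite[Question 1]{CS14} and \cite{SZ17}) and Fu and Straube
\cite[Remark 2]{FS01} asked about the converse.

\begin{question}\label{Question}
Suppose that $\D$ is bounded and pseudoconvex and that $[P,\phi]$ is compact on
the Bergman space for every $\phi\in C(\Dc)$. Must $N_{0,1}$ be compact?
\end{question}

The answer was known to be positive for convex domains, by Fu and Straube
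\cite{FS98}, and for smooth pseudoconvex Hartogs domains in $\C^2$, by
\c{S}ahuto\u{g}lu and Zeytuncu \cite{SZ17}. On domains with bounded intrinsic
geometry, Zimmer \cite{Z21,Z23} described both kinds of compactness through the
Bergman metric. Without pseudoconvexity the answer is negative \cite{CS12}. The
proof for convex domains passes through analytic discs in the boundary. A recent
preprint of Wang, Yuan, and Zhang \cite{WYZ26} shows that this route is not
available in general: it gives a smooth pseudoconvex domain in $\C^3$ with a disc
in its boundary and compact $N_{0,1}$.

We answer Question \ref{Question} affirmatively. The idea is to approximate
every $f$ with $\|f\|+\|\dbar f\|\leq 1$ by a finite sum $\sum\chi_ah_a$, where
the cutoff functions $\chi_a$ do not depend on $f$ and the $h_a$ stay in a bounded
subset of the Bergman space. The approximation is uniform in the domain. Together
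with a heat semigroup estimate and an iteration over scales, this lets us compare
the sizes of $N_{0,1}$ and of the commutators as well. Earlier work on their sizes
includes the essential norm estimates of \v{C}u\v{c}kovi\'c and
\c{S}ahuto\u{g}lu \cite{CuS1,CuS2} on convex and worm domains, and the theorem of
G\"o\u{g}\"u\c{s} and \c{S}ahuto\u{g}lu \cite{GS17} which excludes Schatten
exponents up to $2n$ for $[P,\zb_j]$ on $C^2$-smooth pseudoconvex domains.

\section{Background and Main Results}

Throughout, $n\geq 2$. For a bounded pseudoconvex domain $\D\subset\C^n$ we write
\[A^2_{(p,q)}(\D)\subset K^2_{(p,q)}(\D)\subset L^2_{(p,q)}(\D)\]
for the spaces of square integrable $(p,q)$-forms that have holomorphic
coefficients, are $\dbar$-closed, and are arbitrary, respectively. The first two
coincide when $q=0$. The squared norm of a form is the sum of the squared $L^2$
norms of its coefficients. The Bergman projection $P_{p,q}$ projects orthogonally
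onto $K^2_{(p,q)}(\D)$. For $q\geq 1$, the $\dbar$-Neumann operator $N_{p,q}$ is the
bounded inverse of $\dbar\dbar^*+\dbar^*\dbar$; see \cite{StraubeBook}. An operator
is called compact on a subspace if its restriction to that subspace is compact.
By $C^1(\Dc)$ we mean the restrictions of functions in $C^1(\C^n)$.

\begin{theorem}\label{Thm1}
Suppose that $\D\subset\C^n$ is a bounded pseudoconvex domain, $0\leq p\leq n$,
and $0\leq q\leq n-1$. The following conditions are equivalent:
\begin{itemize}
\item[i.] $N_{p,q+1}$ is compact on $L^2_{(p,q+1)}(\D)$,
\item[ii.] $N_{p,q+1}$ is compact on $A^2_{(p,q+1)}(\D)$,
\item[iii.] $\dbar^*N_{p,q+1}$ is compact on $K^2_{(p,q+1)}(\D)$,
\item[iv.] $\dbar^*N_{p,q+1}$ is compact on $A^2_{(p,q+1)}(\D)$,
\item[v.] $[P_{p,q},\phi]$ is compact on $L^2_{(p,q)}(\D)$ for every
$\phi\in C(\Dc)$,
\item[vi.] $[P_{p,q},\zb_j]$ is compact on $K^2_{(p,q)}(\D)$ for $j=1,\ldots,n$,
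\item[vii.] $[P_{p,q},\zb_j]$ is compact on $A^2_{(p,q)}(\D)$ for $j=1,\ldots,n$.
\end{itemize}
\end{theorem}

The new implication is vii. $\Rightarrow$ i. For $p=q=0$ it answers Question
\ref{Question}. For general $q$ it answers the question about forms with
holomorphic coefficients raised in the remarks after \cite[Lemma 2]{CS14}. The
two conditions of \cite[Theorem 1]{CS14} that are not listed lie between v. and
vi., so they too are equivalent to the others when $q=0$.

We will deduce Theorem \ref{Thm1} from a statement about one symbol at a time.

\begin{theorem}\label{Thm2}
Let $\D,p,q$ be as in Theorem \ref{Thm1} and let $\phi\in C(\Dc)$. The following
conditions are equivalent:
\begin{itemize}
\item[i.] $[P_{p,q},\phi]$ is compact on $A^2_{(p,q)}(\D)$,
\item[ii.] $[P_{p,q},\phi]$ is compact on $K^2_{(p,q)}(\D)$.
\end{itemize}
If $\phi\in C^1(\Dc)$, they are also equivalent to each of the following:
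\begin{itemize}
\item[iii.] $u\mapsto\dbar^*N_{p,q+1}(\dbar\phi\wedge u)$ is compact on
$L^2_{(p,q)}(\D)$,
\item[iv.] $u\mapsto N_{p,q+1}(\dbar\phi\wedge u)$ is compact on
$L^2_{(p,q)}(\D)$.
\end{itemize}
\end{theorem}

For convex domains, the $C^1$ symbols that satisfy ii. were described
geometrically in \cite{CSS20}. Sufficient conditions in terms of compactness
multipliers, related to the easy implication iv. $\Rightarrow$ i., appear in
\cite{CZ16}.

The last theorem is a quantitative form of Theorem \ref{Thm1}. The essential norm
$\|X\|_e$ is the distance from $X$ to the compact operators. For $0<r<\infty$, the
Schatten (quasi-)norm $\|X\|_{\Sch_r}$ is the $\ell^r$ (quasi-)norm of the singular
values of $X$, and is infinite if $X$ is not compact. We write $X\in\Sch_r$ when it
is finite.

\begin{theorem}\label{Thm3}
Let $\D,p,q$ be as in Theorem \ref{Thm1}. Let $\|\cdot\|_*$ be the operator norm,
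the essential norm, or $\|\cdot\|_{\Sch_r}$ with $0<r<\infty$. Then
\[C^{-1}\big\|N_{p,q+1}^{1/2}\big\|_*\leq
\sum_{j=1}^n\big\|[P_{p,q},\zb_j]\big\|_*\leq C\big\|N_{p,q+1}^{1/2}\big\|_*,\]
where $C$ depends only on $n$ and, in the last case, on $r$. In particular,
$N_{0,1}\in\Sch_{r/2}$ if and only if the Hankel operators on the Bergman space
with symbols $\zb_1,\ldots,\zb_n$ all belong to $\Sch_r$.
\end{theorem}

Here the commutators may be taken on $L^2_{(p,q)}(\D)$ or on $K^2_{(p,q)}(\D)$; by
\eqref{EqnComm} below this makes no difference. The substance of the theorem is
the first inequality for $q=0$, since the case $q\geq 1$ follows readily from
\cite[Lemma 1]{CS14}. When $q=0$ and $r\leq 2n$ we will see that all three terms
are infinite. Remarks \ref{RemBall} and \ref{RemTermwise} show that two natural
strengthenings of Theorem \ref{Thm3} are false.

\begin{remark}\label{RemBounded}
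Continuity of $\phi$ cannot be replaced by boundedness in Theorem \ref{Thm2}.
Suppose that $B\Subset\D$ is a ball centered at $0$. Let $\phi_0$ and $\phi$ be the
characteristic functions of $\{\operatorname{Re}z_1>0\}$ and of
$B\cap\{\operatorname{Re}z_1>0\}$. By Montel's theorem, $[P_{0,q},\phi]$ is compact
on $A^2_{(0,q)}(\D)$ for every $q$. Choose a test function $f$ on $\C^n$ with
$\dbar(\phi_0\dbar f)\neq 0$, and then a test $(0,2)$-form $w$ with
$\langle\phi_0\dbar f,\dbar^*w\rangle\neq 0$. Let $g_k$ and $v_k$ be the
$L^2$-normalized dilates of $\dbar f$ and $\dbar^*w$ that concentrate at $0$. Then
$g_k\in K^2_{(0,1)}(\D)$ tends weakly to zero, $v_k\perp K^2_{(0,1)}(\D)$, and
$\langle\phi g_k,v_k\rangle$ is a nonzero constant for large $k$. So
$[P_{0,1},\phi]$ is not compact on $K^2_{(0,1)}(\D)$.
\end{remark}

\section{Proofs of Theorems \ref{Thm1} and \ref{Thm2}}

The complex of $(p,\cdot)$-forms is, up to signs, an orthogonal sum of
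$\binom{n}{p}$ copies of the complex of $(0,\cdot)$-forms. We therefore take $p=0$
and abbreviate to $A^2_q,K^2_q,L^2_q,P_q,N_q$. We put $S_q=\dbar^*N_q$ for
$1\leq q\leq n$ and $S_{n+1}=0$. Smooth functions are understood to be smooth on
$\C^n$, and $\|f\|_F$ is the $L^2$ norm over $\D\cap F$. Constants implied by
$\lesssim$ depend only on $n$.

We use the following standard facts. The operator $S_{q+1}$ is the canonical
solution operator, that is,
\begin{equation}\label{EqnCanonical}
S_{q+1}=(I-P_q)S_{q+1}P_{q+1},\qquad \dbar S_{q+1}=P_{q+1},\qquad
S_{q+1}\dbar=I-P_q,
\end{equation}
the last identity holding on $\Dom\dbar$. Range's formula (\cite{Range84},
\cite[p.~77]{StraubeBook}) reads
\begin{equation}\label{EqnRange}
N_{q+1}=S_{q+1}^*S_{q+1}+S_{q+2}S_{q+2}^*.
\end{equation}
If $q\geq 1$ and $u=\sum'_Ju_Jd\zb_J\in L^2_q$ lies in $\Dom\dbar\cap\Dom\dbar^*$,
then by \cite[Corollary 2.13]{StraubeBook}
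\begin{equation}\label{EqnMorrey}
\sideset{}{'}\sum_J\|\dbar u_J\|^2\leq\|\dbar u\|^2+\|\dbar^*u\|^2.
\end{equation}
Finally, let $\varphi$ be plurisubharmonic on a pseudoconvex open set
$U\subset\C^n$, and let $g$ be a $\dbar$-closed $(0,1)$-form in
$L^2(U,e^{-\varphi})$. By \cite[Theorem 4.4.2]{HormanderBook} there is a solution
of $\dbar v=g$ with
\begin{equation}\label{EqnHormander}
\int_U|v|^2e^{-\varphi}(1+|z|^2)^{-2}\,dV\leq\int_U|g|^2e^{-\varphi}\,dV.
\end{equation}

Multiplication by $z_j$ preserves $K^2_q$, and taking adjoints gives
$P_q\zb_j(I-P_q)=0$. Hence for every $u\in L^2_q$
\begin{equation}\label{EqnComm}
-[P_q,\zb_j]u=(I-P_q)\zb_jP_qu=S_{q+1}(d\zb_j\wedge P_qu).
\end{equation}

Let $W_q$ be the Hilbert space of all $u\in L^2_q$ for which
\[\|u\|_W^2=\|u\|^2+\sideset{}{'}\sum_J\|\dbar u_J\|^2\]
is finite. Thus $A^2_q\subset W_q\subset\Dom\dbar$. If $q\geq 1$ and
$f\in L^2_{q-1}$, then \eqref{EqnCanonical} gives $S_q^*f\in K^2_q\cap\Dom\dbar^*$
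and $\dbar^*S_q^*f=(I-P_{q-1})f$. So by \eqref{EqnMorrey}
\begin{equation}\label{EqnAdjoint}
S_q^*:L^2_{q-1}\to W_q\text{ is bounded and has range in }K^2_q,
\qquad 1\leq q\leq n.
\end{equation}

The first lemma is \cite[Lemma 1]{CS14}, together with two consequences drawn in
that paper. We repeat the short argument because we need linearity and uniform
constants.

\begin{lemma}\label{LemSplit}
For $1\leq q\leq n-1$ there are linear operators $G_j:L^2_{q+1}\to K^2_q$ with
$\|G_j\|\lesssim 1$ such that
\[S_{q+1}=-\sum_{j=1}^n[P_q,\zb_j]G_j=-(I-P_q)\sum_{j=1}^nd\zb_j\wedge S_qG_j.\]
\end{lemma}

\begin{proof}
Write $f=S_{q+1}g$ as $\sum_jd\zb_j\wedge f_j$, where the $j$th summand consists of
the terms whose increasing multi-index begins with $j$. Put $G_jg=-\dbar f_j$.
Since $\dbar^*f=0$ and $\dbar f=P_{q+1}g$, \eqref{EqnMorrey} gives
$\|G_jg\|\lesssim\|g\|$. The forms $G_jg$ are $\dbar$-closed, and
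\[P_{q+1}g=\sum_jd\zb_j\wedge G_jg=-\dbar\sum_jd\zb_j\wedge S_qG_jg.\]
Now apply $S_{q+1}$ and use \eqref{EqnComm} and \eqref{EqnCanonical}.
\end{proof}

Approximation of local Bergman functions by global ones, through a bounded
operator built from H\"ormander's estimate, is due to \c{S}ahuto\u{g}lu
\cite[Lemma 3]{S12}. The next lemma is a scale invariant version. The polynomial
growth bound \eqref{EqnGrowth} will be needed for Theorem \ref{Thm3}.

\begin{lemma}\label{LemLocal}
Let $a\in\C^n$, $\delta>0$, and $m\geq 2$. There is a bounded linear operator
$R_a:L^2_0\to A^2_0$ such that for all $f\in W_0$
\begin{gather}
\int_\D|R_af|^2\Big(1+\frac{|z-a|^2}{\delta^2}\Big)^{-m}dV
\leq\|f\|^2_{B(a,3\delta)},\label{EqnGrowth}\\
\|f-R_af\|^2_{B(a,\delta)}\lesssim
\delta^2\|\dbar f\|^2_{B(a,3\delta)}+2^{-m}\|f\|^2_{B(a,3\delta)}.\label{EqnLocal}
\end{gather}
\end{lemma}

\begin{proof}
After a translation and a dilation we may take $a=0$ and $\delta=1$. The open set
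$U=\D\cap B(0,3)$ is pseudoconvex; if it is empty we put $R_a=0$. Let $h$ be the
orthogonal projection of $f|_U$ onto the holomorphic functions in $L^2(U)$. For
$f\in W_0$, the function $f-h$ is the minimal solution of $\dbar v=\dbar f$ on $U$.
So \eqref{EqnHormander} with $\varphi=0$ gives $\|f-h\|_U\leq 10\|\dbar f\|_U$.

Fix $\theta\in C_0^\infty(B(0,3))$ with $0\leq\theta\leq 1$ and $\theta=1$ on
$B(0,2)$, and extend $\theta h$ by zero to $\D$. Let $R_af$ be the orthogonal
projection of $\theta h$ onto the holomorphic functions in
$L^2(\D,(1+|z|^2)^{-m})$. Then \eqref{EqnGrowth} holds for all $f\in L^2_0$, and
$R_a$ is bounded into $A^2_0$ because $\D$ is bounded. The function
$v=\theta h-R_af$ is the minimal solution of $\dbar v=h\dbar\theta$ in this
weighted space. We apply \eqref{EqnHormander} on $\D$ with
$\varphi=(m-2)\log(1+|z|^2)$. Since $\dbar\theta=0$ on $B(0,2)$, we get
\[2^{-m}\|v\|^2_{B(0,1)}\leq\int_\D\frac{|v|^2\,dV}{(1+|z|^2)^m}
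\leq\int_U\frac{|h|^2|\dbar\theta|^2\,dV}{(1+|z|^2)^{m-2}}
\lesssim 5^{-m}\|f\|_U^2.\]
On $\D\cap B(0,1)$ we have $f-R_af=(f-h)+v$, and \eqref{EqnLocal} follows.
\end{proof}

We now patch these approximations together. (Patching local holomorphic
approximations of a \emph{symbol} is a familiar device for Hankel operators; see
\cite{Luecking92}.) Every point of $\C^n=\mathbb{R}^{2n}$ is within distance $1/2$
of the lattice $\Lambda=(2n)^{-1/2}\mathbb{Z}^{2n}$. So we can fix a nonnegative
$\chi\in C_0^\infty(B(0,1))$ whose $\Lambda$-translates sum to $1$. Given
$0<\delta\leq 1/2$, let $m$ be the least integer with $2^{-m}\leq\delta^2$, and put
\[\chi_a(z)=\chi\Big(\frac{z-a}{\delta}\Big),\qquad
T_\delta u=\sum_{a\in\delta\Lambda}\chi_aR_au.\]
The sum has finitely many nonzero terms, and $R_a$ acts on forms coefficientwise,
so that $R_a:L^2_q\to A^2_q$.

\begin{lemma}\label{LemGlobal}
For $u\in W_q$ and $0<\delta\leq 1/2$ we have
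\[\|u-T_\delta u\|\lesssim\delta\|u\|_W\qquad\text{and}\qquad
\|T_\delta u\|_W\lesssim\|u\|_W.\]
\end{lemma}

\begin{proof}
It is enough to treat a function $u$. The balls $B(a,3\delta)$, $a\in\delta\Lambda$,
have overlap bounded in terms of $n$. Hence \eqref{EqnLocal} gives
\[\sum_a\|u-R_au\|^2_{B(a,\delta)}\lesssim\delta^2\|u\|_W^2.\]
Since $\sum\chi_a=1$ and $\sum\dbar\chi_a=0$,
\[u-T_\delta u=\sum_a\chi_a(u-R_au),\qquad
\dbar T_\delta u=\sum_a(R_au-u)\dbar\chi_a.\]
Both estimates follow from the bounded overlap and
$|\dbar\chi_a|\lesssim\delta^{-1}$.
\end{proof}

For $\phi\in C(\Dc)$ define $D_\phi:W_q\to L^2_q$ by
\[D_\phi u=(I-P_q)(\phi u)-S_{q+1}(\phi\,\dbar u).\]
This operator is linear in $\phi$, and its norm is at most a constant, depending
on $\D$, times $\|\phi\|_\infty$. For $\phi\in C^1(\Dc)$ let
$E_\phi u=\dbar\phi\wedge u$. Applying \eqref{EqnCanonical} to $\phi u$ gives
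\begin{equation}\label{EqnD}
D_\phi=S_{q+1}E_\phi\quad\text{on }W_q,\qquad\phi\in C^1(\Dc).
\end{equation}

\begin{lemma}\label{LemD}
Let $0\leq q\leq n-1$ and $\phi\in C(\Dc)$. If $[P_q,\phi]$ is compact on $A^2_q$,
then $D_\phi:W_q\to L^2_q$ is compact.
\end{lemma}

\begin{proof}
For $h\in A^2_q$ write $\phi h=k+e$ with $k=P_q(\phi h)$ and $e=-[P_q,\phi]h$. As
$k$ is $\dbar$-closed, $(I-P_q)(\chi_ak)=S_{q+1}(\dbar\chi_a\wedge k)$. Therefore
\[D_\phi(\chi_ah)=(I-P_q)(\chi_ae)-S_{q+1}(\dbar\chi_a\wedge e).\]
By hypothesis $h\mapsto e$ is compact. It follows that $D_\phi T_\delta$ is compact
for each $\delta$.

Let $\psi$ be smooth. By \eqref{EqnD} and Lemma \ref{LemGlobal},
\begin{align*}
\|D_\phi(u-T_\delta u)\|
&\leq\|D_{\phi-\psi}(u-T_\delta u)\|+\|S_{q+1}E_\psi(u-T_\delta u)\|\\
&\leq C_\D\big(\|\phi-\psi\|_\infty+\delta\|\dbar\psi\|_\infty\big)\|u\|_W,
\end{align*}
where the supremum norms are taken over $\D$. Choosing first $\psi$ and then
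$\delta$, we see that $D_\phi$ is a norm limit of the compact operators
$D_\phi T_\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm2}]
Clearly ii. $\Rightarrow$ i., and the two coincide if $q=0$. Assume i. and
$q\geq 1$, and put $X_\phi=(I-P_q)\phi P_q$. For smooth $\psi$ we have
$\psi P_qu=\dbar(\psi S_qu)-E_\psi S_qu$, and so $X_\psi=-(I-P_q)E_\psi S_q$. By
\eqref{EqnAdjoint}, $X_\psi^*$ maps $L^2_q$ boundedly into $W_q\cap K^2_q$. On that
space $X_\phi=D_\phi$. Thus $X_\phi X_\psi^*$ is compact by Lemma \ref{LemD}.
Letting $\psi\to\phi$ uniformly on $\Dc$, we find that $X_\phi X_\phi^*$ is compact.
Hence so is $X_\phi$, which is ii.

From now on let $\phi\in C^1(\Dc)$ and $0\leq q\leq n-1$. By \eqref{EqnRange},
\begin{equation}\label{EqnSN}
\|S_{q+1}w\|^2\leq\langle N_{q+1}w,w\rangle,\qquad w\in L^2_{q+1},
\end{equation}
so iv. $\Rightarrow$ iii. Also iii. $\Rightarrow$ ii., since
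$[P_q,\phi]=-S_{q+1}E_\phi$ on $K^2_q$.

To prove i. $\Rightarrow$ iii., put $Y_\phi=S_{q+1}E_\phi$. For smooth $\psi$, the
operator $E_\psi^*$ is multiplication by a matrix of smooth functions. So by
\eqref{EqnAdjoint}, $Y_\psi^*=E_\psi^*S_{q+1}^*$ maps $L^2_q$ boundedly into $W_q$.
By \eqref{EqnD} and Lemma \ref{LemD}, $Y_\phi Y_\psi^*=D_\phi Y_\psi^*$ is compact.
Letting $\psi\to\phi$ in $C^1$, we conclude that $Y_\phi Y_\phi^*$, and hence
$Y_\phi$, is compact.

It remains to prove iii. $\Rightarrow$ iv. By \eqref{EqnRange} it suffices to show
that $S_{q+2}^*E_\phi$ is compact, and we may assume $q\leq n-2$. Let $u_k\to 0$
weakly in $L^2_q$, and put $w_k=E_\phi u_k$ and $v_k=(I-P_{q+1})w_k$. Fix $j$. Since
$z_jP_{q+1}w_k=\dbar(z_jY_\phi u_k)$, condition iii. gives
\[e_k:=S_{q+1}(z_jv_k)=Y_\phi(z_ju_k)-(I-P_q)(z_jY_\phi u_k)\to 0\]
in norm. Now $\dbar e_k=P_{q+1}(z_jv_k)$, and $v_k$ is orthogonal to
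$\dbar(\zb_je_k)$. Hence
\[\|P_{q+1}(z_jv_k)\|^2=\langle v_k,\zb_j\dbar e_k\rangle
=-\langle v_k,d\zb_j\wedge e_k\rangle\to 0.\]
Taking adjoints in Lemma \ref{LemSplit} and \eqref{EqnComm}, both in degree $q+1$,
we obtain $S_{q+2}^*w_k=\sum_jG_j^*P_{q+1}(z_jv_k)\to 0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm1}]
The implications i. $\Rightarrow$ ii., iii. $\Rightarrow$ iv., and
v. $\Rightarrow$ vi. $\Rightarrow$ vii. are trivial. Inequality \eqref{EqnSN} gives
i. $\Rightarrow$ iii. and ii. $\Rightarrow$ iv., while \eqref{EqnComm} gives
iv. $\Rightarrow$ vii. If iii. holds, then $S_{q+1}$ is compact on $L^2_{q+1}$ by
\eqref{EqnCanonical}. So $X_\phi=(I-P_q)\phi P_q=S_{q+1}E_\phi P_q$ is compact for
smooth $\phi$. Since $[P_q,\phi]=X_{\overline{\phi}}^*-X_\phi$, uniform approximation
yields v. Thus i. implies every condition, and every condition implies vii.

Assume vii. By Theorem \ref{Thm2} with $\phi=\zb_j$, the operator
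$u\mapsto N_{q+1}(d\zb_j\wedge u)$ is compact on $L^2_q$ for each $j$. Every
$w\in L^2_{q+1}$ can be written as $\sum_jd\zb_j\wedge u_j$ with
$\sum_j\|u_j\|^2=\|w\|^2$. Therefore $N_{q+1}$ is compact.
\end{proof}

For continuous symbols we can now start the percolation of
\cite[Theorem 2]{CS14} at the level of functions. By Remark \ref{RemBounded}, this
is not possible for all bounded symbols.

\begin{corollary}
Let $\D\subset\C^n$ be a bounded pseudoconvex domain and $\phi\in C(\Dc)$. If
$[P_{0,0},\phi]$ is compact on the Bergman space, then $[P_{p,q},\phi]$ is compact
on $K^2_{(p,q)}(\D)$ for $0\leq p\leq n$ and $0\leq q\leq n-1$.
\end{corollary}

\begin{proof}
For $h\in A^2_q$ the form $\sum'_JP_0(\phi h_J)d\zb_J$ is $\dbar$-closed. Hence
$\|[P_q,\phi]h\|^2\leq\sum'_J\|[P_0,\phi]h_J\|^2$. So $[P_q,\phi]$ is compact on
$A^2_q$, and Theorem \ref{Thm2} applies.
\end{proof}

\section{Proof of Theorem \ref{Thm3}}

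For a bounded operator $X$ and $s>0$, let $\kappa(s,X)$ be the rank, possibly
infinite, of the spectral projection of $|X|=(X^*X)^{1/2}$ for $(s,\infty)$. Then
\begin{gather*}
\|X\|=\inf\{s:\kappa(s,X)=0\},\qquad \|X\|_e=\inf\{s:\kappa(s,X)<\infty\},\\
\|X\|_{\Sch_r}^r=\int_0^\infty rs^{r-1}\kappa(s,X)\,ds.
\end{gather*}
Write $P=P_0$ and define the nonincreasing functions
\[\nu(s)=\kappa(s,S_1),\qquad
\mu(s)=\frac1s\sum_{j=1}^n\int_s^\infty\kappa(t,[P,\zb_j])\,dt.\]
Let $L=\dbar^*\dbar$ on functions. This is a nonnegative self-adjoint operator with
form domain $W_0$ and kernel $A^2_0$. Let $\Pi_s$ be its spectral projection for
the open interval $(0,s^{-2})$. By \eqref{EqnCanonical}, $S_1S_1^*$ vanishes on
$A^2_0$ and inverts $L$ on the orthogonal complement. Consequently the rank of
$\Pi_s$ is $\nu(s)$.

The first lemma says that, on the kernel of $\Pi_\rho$, the Bergman projection is
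local at distances much larger than $\rho$. Its proof is the weighted energy
argument of Gaffney and Davies; see \cite{Davies92}.

\begin{lemma}\label{LemHeat}
Let $F\subset\C^n$ be closed and nonempty, and let $d,\rho>0$. Suppose that
$g\in W_0$, that $\Pi_\rho g=0$, and that $\dbar g=0$ on
$\{z\in\D:\dist(z,F)<d\}$. Then
\[\|g-Pg\|_F\leq e^{-d/(2\rho)}\big(\|g\|+\rho\|\dbar g\|\big).\]
\end{lemma}

\begin{proof}
The Lipschitz function $\omega=e^{-\dist(\cdot,F)/\rho}$ satisfies
$|\dbar\omega|\leq\omega/(2\rho)$. Put $u=e^{-tL}g$, $v=u-g$, and
$y(t)=\|\omega v\|^2$. For $t>0$ we have $u\in\Dom L$ and $\omega^2v\in W_0$, so
\begin{align*}
y'&=-2\operatorname{Re}\big\langle\dbar u,\,
\omega^2\dbar u-\omega^2\dbar g+2\omega v\dbar\omega\big\rangle\\
&\leq-2\|\omega\dbar u\|^2
+2\|\omega\dbar u\|\big(\|\omega\dbar g\|+\rho^{-1}\|\omega v\|\big)\\
&\leq\|\omega\dbar g\|^2+\rho^{-2}y.
\end{align*}
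As $y(0)=0$ and $\|\omega\dbar g\|\leq e^{-d/\rho}\|\dbar g\|$, it follows that
$y(t)\leq\rho^2e^{t/\rho^2-2d/\rho}\|\dbar g\|^2$. Take $t=\rho d$. Since $\omega=1$
on $F$, we get $\|u-g\|_F\leq\rho e^{-d/(2\rho)}\|\dbar g\|$. Since $\Pi_\rho g=0$,
the spectral theorem gives $\|u-Pg\|\leq e^{-t/\rho^2}\|g\|=e^{-d/\rho}\|g\|$. Adding
the two estimates proves the lemma.
\end{proof}

Let $x=(x_1,\ldots,x_{2n})$ be the real coordinates. If
$\psi=\sum_\xi\widehat{\psi}(\xi)e^{i\xi\cdot x}$ is smooth and periodic with respect
to a lattice in $\mathbb{R}^{2n}$, we put
\[\beta(\psi)=\sum_\xi(|\xi_1|+\cdots+|\xi_{2n}|)\,|\widehat{\psi}(\xi)|<\infty.\]

\begin{lemma}\label{LemPeriodic}
Let $\psi$ be as above and let $c>0$ satisfy $\mu(c)<\infty$. There is a closed
subspace $V\subset L^2_0$ of codimension at most $\mu(c)$ such that
$\|[P,\psi]h\|\leq 2c\beta(\psi)\|h\|$ for $h\in V$.
\end{lemma}

\begin{proof}
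Say that an operator has size $b$ if it equals $X+Y$ with $\|X\|\leq bc$ and
$\|Y\|_{\Sch_1}\leq bc\mu(c)$. Sizes add under sums, and they are unchanged by
adjoints and by multiplication by unitary operators. For $Z=[P,\zb_j]$ we have
$|Z|=\min(|Z|,c)+(|Z|-c)_+$, and the last term has trace
$\int_c^\infty\kappa(t,Z)\,dt\leq c\mu(c)$. By the polar decomposition,
$[P,\zb_j]$ has size $1$. So do $[P,z_j]=-[P,\zb_j]^*$ and therefore all $[P,x_k]$.
The identity
\[[P,e^{i\xi\cdot x}]
=i\int_0^1e^{i(1-t)\xi\cdot x}\,[P,\xi\cdot x]\,e^{it\xi\cdot x}\,dt\]
now shows that $[P,\psi]=X+Y$ has size $\beta(\psi)$. At most $\mu(c)$ singular
values of $Y$ exceed $c\beta(\psi)$. Let $V$ be the orthogonal complement of the
corresponding eigenvectors of $|Y|$.
\end{proof}

The main step is the following inequality between two scales.

\begin{proposition}\label{PropScales}
For every $r>2n$ there are $\rho>1$ and $c>0$, depending only on $n$ and $r$, such
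that on every bounded pseudoconvex domain in $\C^n$
\[\nu(s)\leq\frac{\rho^r}{2}\big(\nu(\rho s)+\mu(cs)\big),\qquad s>0.\]
\end{proposition}

\begin{proof}
Replacing $\D$ by $s^{-1}\D$ divides $S_1$ and $[P,\zb_j]$ by $s$, up to unitary
equivalence. So we may assume $s=1$.

We first choose the constants. By Lemma \ref{LemGlobal} we can fix
$\delta\leq 1/2$, and with it $m$, depending only on $n$, so that
\begin{equation}\label{EqnQuarter}
\|f-T_\delta f\|\leq\tfrac14\qquad\text{whenever }\|f\|\leq 1\text{ and }
\|\dbar f\|\leq 1.
\end{equation}
For an integer $M\geq 2$ put
\[\ell=\frac{\delta M}{4\sqrt{2n}},\qquad\rho=(2M^{2n})^{1/r}.\]
Because $r>2n$, the ratio $\ell/\rho$ grows like a positive power of $M$. Fix $M$ so
large that $\ell\geq 1$ and
\begin{equation}\label{EqnM}
M^{2n+m}(1+\rho)e^{-\ell/(4\rho)}\leq\tfrac14.
\end{equation}
Let $\gamma$ run over the $M^{2n}$ cosets of $M\delta\Lambda$ in $\delta\Lambda$. The
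functions $\psi_\gamma=\sum_{a\in\gamma}\chi_a$ are smooth and periodic, take values
in $[0,1]$, and do not depend on $\D$. Choose $c>0$ so that
\begin{equation}\label{Eqnc}
2cM^{2n+m}\max_\gamma\beta(\psi_\gamma)\leq\tfrac14.
\end{equation}

Next we group the terms of $T_\delta$ by cosets. Let
$\eta_a=\min\{1,(2-|z-a|/\ell)_+\}$. This function equals $1$ on $B(a,\ell)$,
vanishes off $B(a,2\ell)$, and satisfies $|\dbar\eta_a|\leq 1$. For $f\in W_0$ put
\[g_\gamma=\sum_{a\in\gamma}\eta_aR_af\in W_0,\]
which depends linearly on $f$. Distinct points of $\gamma$ are at least $4\ell$
apart, so the balls $B(a,2\ell)\supset B(a,3\delta)$, $a\in\gamma$, are disjoint.
It follows that $T_\delta f=\sum_\gamma\psi_\gamma g_\gamma$. Since
$\ell-\delta\geq\ell/2$, it also follows that $\dbar g_\gamma=0$ at distance less
than $\ell/2$ from the support of $\psi_\gamma$. On $B(a,2\ell)$ we have
$1+|z-a|^2/\delta^2\leq M^2$, so \eqref{EqnGrowth} gives
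\begin{equation}\label{Eqng}
\|g_\gamma\|\leq M^m\|f\|,\qquad\|\dbar g_\gamma\|\leq M^m\|f\|.
\end{equation}

Since $\rho^r/2=M^{2n}$, the proposition asserts that
$\nu(1)\leq M^{2n}(\nu(\rho)+\mu(c))$. Suppose that this fails; in particular the
right side is finite. Let $V_\gamma$ be the subspace given by Lemma
\ref{LemPeriodic} for $\psi_\gamma$. The requirements
\[\Pi_\rho g_\gamma=0\quad\text{and}\quad Pg_\gamma\in V_\gamma
\quad\text{for every }\gamma\]
impose at most $M^{2n}(\nu(\rho)+\mu(c))$ linear conditions on $f$. So they are met
by some unit vector $f$ in the range of $\Pi_1$. This $f$ satisfies $Pf=0$ and
$\|\dbar f\|\leq 1$. As $(I-P)\psi_\gamma P=-[P,\psi_\gamma]P$, we obtain
\[1=\|(I-P)f\|\leq\|f-T_\delta f\|
+\sum_\gamma\|\psi_\gamma(g_\gamma-Pg_\gamma)\|
+\sum_\gamma\|[P,\psi_\gamma]Pg_\gamma\|.\]
The first term on the right is at most $1/4$ by \eqref{EqnQuarter}. The second is
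at most $1/4$ by Lemma \ref{LemHeat} with $d=\ell/2$, \eqref{Eqng}, and
\eqref{EqnM}. The third is at most $1/4$ by Lemma \ref{LemPeriodic}, \eqref{Eqng},
and \eqref{Eqnc}. This is a contradiction.
\end{proof}

The exponents $r\leq 2n$ are covered by the next lemma. For $C^2$-smooth
pseudoconvex domains it is contained in \cite[Theorem 1]{GS17}, whose proof uses a
strongly pseudoconvex boundary point. We use instead Bergman's basis of minimal
functions and a trace computation of the kind made by Berger and Shaw
\cite{BergerShaw73}.

\begin{lemma}\label{LemCutoff}
On every bounded domain $\D\subset\C^n$, $n\geq 2$, we have
$[P,\zb_1]\notin\Sch_{2n}$.
\end{lemma}

\begin{proof}
We may assume $0\in\D$. Order the multi-indices by length, and lexicographically
within each length. Let $F_\alpha\in A^2_0$ be the function of least norm whose
Taylor series at $0$ is $z^\alpha$ plus later terms. It is orthogonal to every
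function in $A^2_0$ whose series has only terms later than $z^\alpha$. Hence, with
$b_\alpha=\|F_\alpha\|$, the functions $e_\alpha=F_\alpha/b_\alpha$ form an
orthonormal basis of $A^2_0$. If $\Delta\subset\D$ is a polydisc centered at $0$,
then $\|z^\alpha\|_\Delta\leq b_\alpha\leq\|z^\alpha\|$. So for some $A>1$
\begin{equation}\label{Eqnb}
A^{-|\alpha|-1}\leq b_\alpha\leq A^{|\alpha|+1}.
\end{equation}

Let $Z$ be multiplication by $z_1$ on $A^2_0$, and put
$\alpha'=\alpha+(1,0,\ldots,0)$. The series of $z_1F_\alpha$ is $z^{\alpha'}$ plus
later terms. Thus $\langle Ze_\alpha,e_{\alpha'}\rangle=b_{\alpha'}/b_\alpha$, and
$\langle Ze_\alpha,e_\lambda\rangle=0$ if $|\lambda|\leq|\alpha|$. Since
$\|[P,\zb_1]h\|^2=\|Zh\|^2-\|Z^*h\|^2$ for $h\in A^2_0$, we get
\[\sigma_k:=\sum_{|\alpha|\leq k}\|[P,\zb_1]e_\alpha\|^2
=\sum_{|\alpha|\leq k<|\lambda|}|\langle Ze_\alpha,e_\lambda\rangle|^2
\geq\sum_{|\alpha|=k}\frac{b_{\alpha'}^2}{b_\alpha^2}.\]
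Fix $K\geq 1$ and $(\alpha_2,\ldots,\alpha_n)$ of length at most $K$. Let $\alpha_1$
run over the $K$ values for which $K\leq|\alpha|<2K$. The product of the ratios
$b_{\alpha'}/b_\alpha$ telescopes, and by \eqref{Eqnb} it is at least $A^{-5K}$. By
the arithmetic-geometric mean inequality, the sum of their squares is at least
$KA^{-10}$. Summing over $(\alpha_2,\ldots,\alpha_n)$ gives
\begin{equation}\label{EqnSigma}
\sigma_{2K}\geq\frac1K\sum_{k=K}^{2K-1}\sigma_k\geq\frac{K^{n-1}}{(n-1)!\,A^{10}}.
\end{equation}

If $[P,\zb_1]\in\Sch_{2n}$, then $\sum_\alpha\|[P,\zb_1]e_\alpha\|^{2n}<\infty$. For
each fixed $k$, H\"older's inequality gives
\[\sigma_{2K}\leq\sigma_k
+(2K+1)^{n-1}\Big(\sum_{|\alpha|>k}\|[P,\zb_1]e_\alpha\|^{2n}\Big)^{1/n}.\]
As $n\geq 2$, this implies $\sigma_{2K}=o(K^{n-1})$, contrary to \eqref{EqnSigma}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm3}]
The two terms in \eqref{EqnRange} act on $K^2_{q+1}$ and on its orthogonal
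complement, respectively. So $N_{q+1}^{1/2}=|S_{q+1}|+|S_{q+2}^*|$ and
$|S_{q+1}|=N_{q+1}^{1/2}P_{q+1}$. By the second formula in Lemma \ref{LemSplit},
$\|S_{q+2}\|_*\leq C\|S_{q+1}\|_*$. Hence $\|N_{q+1}^{1/2}\|_*$ is comparable to
$\|S_{q+1}\|_*$. By \eqref{EqnComm}, $\|[P_q,\zb_j]\|_*\leq\|S_{q+1}\|_*$. It remains
to prove
\begin{equation}\label{EqnGoal}
\|S_{q+1}\|_*\leq C\sum_{j=1}^n\|[P_q,\zb_j]\|_*.
\end{equation}
For $q\geq 1$ this follows from the first formula in Lemma \ref{LemSplit}. For
$q=0$ and $\|\cdot\|_*=\|\cdot\|_{\Sch_r}$ with $r\leq 2n$, the right side is
infinite by Lemma \ref{LemCutoff}.

Now let $q=0$ and $r>2n$; for the operator norm and the essential norm take
$r=2n+1$. Iterating Proposition \ref{PropScales} gives
\begin{equation}\label{EqnIterate}
\nu(s)\leq\sum_{k=0}^{K-1}\Big(\frac{\rho^r}{2}\Big)^{k+1}\mu(c\rho^ks)
\end{equation}
as soon as $\rho^Ks\geq\|S_1\|$, because then $\nu(\rho^Ks)=0$. If
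$cs>\max_j\|[P,\zb_j]\|$, every term of the sum is zero. If
$cs>\max_j\|[P,\zb_j]\|_e$, every term is finite. This proves \eqref{EqnGoal}, with
$C=1/c$, for the operator norm and the essential norm. Finally, Fubini's theorem
gives
\[\int_0^\infty rs^{r-1}\mu(s)\,ds=\frac{1}{r-1}\sum_{j=1}^n\|[P,\zb_j]\|_{\Sch_r}^r.\]
We let $K\to\infty$ in \eqref{EqnIterate} and integrate against $rs^{r-1}\,ds$. The
$k$th term acquires the factor $(c\rho^k)^{-r}$, and so
\[\|S_1\|_{\Sch_r}^r\leq\frac{(\rho/c)^r}{r-1}
\Big(\sum_{k=0}^\infty2^{-k-1}\Big)\sum_{j=1}^n\|[P,\zb_j]\|_{\Sch_r}^r.\]
This is \eqref{EqnGoal} in the remaining case.
\end{proof}

\begin{remark}\label{RemBall}
In contrast with Theorem \ref{Thm1}, the commutators in Theorem \ref{Thm3} cannot
in general be restricted to $A^2_{(p,q)}(\D)$ when $q\geq 1$. Let $\D$ be the unit
ball and $q=n-1$. Then $N_n=S_n^*S_n$ is four times the inverse of the Dirichlet
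Laplacian. It sends a coefficient $h$ that is a homogeneous holomorphic polynomial
of degree $k$ to $(1-|z|^2)h/(n+k)$. So the singular values of $S_n$ on $A^2_n$ are
$((n+k)(n+k+1))^{-1/2}$, with multiplicity $\binom{n+k-1}{n-1}$. By
\eqref{EqnComm}, the restricted commutators lie in $\Sch_r$ for every $r>n$. But
$N_n^{1/2}\notin\Sch_{2n}$ by Weyl's law.
\end{remark}

\begin{remark}\label{RemTermwise}
Let $s_i(X)=\inf\{s:\kappa(s,X)<i\}$ be the $i$th singular value. One might hope to
improve Theorem \ref{Thm3} to $s_{Ci}(N_1^{1/2})\leq C\sum_js_i([P,\zb_j])$ for all
$i$, with an integer $C$ independent of $\D$. This fails for the bounded
pseudoconvex domains
\[\D_t=\big\{(z,w)\in\C^2:w\neq 0,\ \big|\log|w|^2+2t\big|<t(1-|z|^2)\big\},
\qquad t\geq 1.\]
The subspaces $\{f(z)w^{k-1}\}$, $k\in\mathbb{Z}$, of $L^2(\D_t)$ are mutually
orthogonal and invariant under $P$ and $\zb$, and their closed span contains the
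Bergman space. Up to a constant factor in the norm, the $k$th one is $L^2$ of the
unit disc with the weight $\lambda_k=\sinh(|k|t(1-|z|^2))$ if $k\neq 0$, and
$\lambda_0=1-|z|^2$ if $k=0$. For $k\neq 0$ we have
$(-\log\lambda_k)_{z\zb}\geq t$, so H\"ormander's estimate
\cite[Lemma 4.4.1]{HormanderBook} bounds the norm of $[P,\zb]$ on this subspace by
$O(t^{-1/2})$. For $k=0$, a computation with monomials gives the singular values
$\sqrt{2/((i+1)(i+2))}$, $i\geq 1$. Since $|w|<e^{-t/2}$, it follows that
\[s_i([P,\zb])+s_i([P,\overline{w}])\lesssim i^{-1}+t^{-1/2}.\]
On the other hand, if $u$ is a test function on $\{|z|<1/2\}$, then
$F=w^{-1}\lambda_0^{-1}\partial u/\partial z$ is orthogonal to the Bergman space.
Let $u$ range over the span of $i$ disjointly supported copies of a fixed bump
function, scaled to diameter comparable to $i^{-1/2}$. Then
$\|\dbar F\|\lesssim\sqrt{i}\,\|F\|$, uniformly in $t$. Hence
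$s_i(N_1^{1/2})\geq s_i(S_1)\gtrsim i^{-1/2}$ for all $i$ and $t$. Taking
$t=i^2\to\infty$ refutes the proposed inequality.
\end{remark}

We end with a geometric consequence of Theorem \ref{Thm3}. Fu
\cite[Theorem 1.1]{Fu08} proved that a smooth bounded pseudoconvex domain in $\C^2$
is of finite type if and only if the spectral counting function of the
$\dbar$-Neumann Laplacian on $(0,1)$-forms grows at most polynomially. The latter
condition says that $N_{0,1}$ belongs to some Schatten class. So finite type can be
read off from two Hankel operators.

\begin{corollary}
A smooth bounded pseudoconvex domain in $\C^2$ is of finite type if and only if,
for some $r<\infty$, the Hankel operators on its Bergman space with symbols $\zb_1$
and $\zb_2$ belong to $\Sch_r$.
\end{corollary}

\begin{thebibliography}{99}

\bibitem{BergerShaw73}
C.~A. Berger and B.~I. Shaw, \emph{Selfcommutators of multicyclic hyponormal
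operators are always trace class}, Bull. Amer. Math. Soc. \textbf{79} (1973),
1193--1199.

\bibitem{CD97}
D.~W. Catlin and J.~P. D'Angelo, \emph{Positivity conditions for bihomogeneous
polynomials}, Math. Res. Lett. \textbf{4} (1997), 555--567.

\bibitem{CS12}
M.~\c{C}elik and S.~\c{S}ahuto\u{g}lu, \emph{On compactness of the $\dbar$-Neumann
problem and Hankel operators}, Proc. Amer. Math. Soc. \textbf{140} (2012),
153--159.

\bibitem{CS14}
M.~\c{C}elik and S.~\c{S}ahuto\u{g}lu, \emph{Compactness of the $\dbar$-Neumann
operator and commutators of the Bergman projection with continuous functions},
J. Math. Anal. Appl. \textbf{409} (2014), 393--398; arXiv:1211.5022.

\bibitem{CSS20}
M.~\c{C}elik, S.~\c{S}ahuto\u{g}lu, and E.~J. Straube, \emph{A sufficient condition
for compactness of Hankel operators}, arXiv:2011.02656.

\bibitem{CZ16}
M.~\c{C}elik and Y.~E. Zeytuncu, \emph{Obstructions for compactness of Hankel
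operators: compactness multipliers}, Illinois J. Math. \textbf{60} (2016),
563--585.

\bibitem{CuS1}
\v{Z}.~\v{C}u\v{c}kovi\'c and S.~\c{S}ahuto\u{g}lu, \emph{Essential norm estimates
for Hankel operators on convex domains in $\C^2$}, arXiv:1509.02394.

\bibitem{CuS2}
\v{Z}.~\v{C}u\v{c}kovi\'c and S.~\c{S}ahuto\u{g}lu, \emph{Essential norm estimates
for the $\dbar$-Neumann operator on convex domains and worm domains},
arXiv:1509.02606.

\bibitem{Davies92}
E.~B. Davies, \emph{Heat kernel bounds, conservation of probability and the Feller
property}, J. Anal. Math. \textbf{58} (1992), 99--119.

\bibitem{Fu08}
S.~Fu, \emph{Hearing the type of a domain in $\C^2$ with the $\dbar$-Neumann
Laplacian}, Adv. Math. \textbf{219} (2008), 568--603; arXiv:math/0508475.

\bibitem{FS98}
S.~Fu and E.~J. Straube, \emph{Compactness of the $\dbar$-Neumann problem on convex
domains}, J. Funct. Anal. \textbf{159} (1998), 629--641.

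\bibitem{FS01}
S.~Fu and E.~J. Straube, \emph{Compactness in the $\dbar$-Neumann problem}, Complex
analysis and geometry (Columbus, OH, 1999), de Gruyter, Berlin, 2001, 141--160;
arXiv:math/9912122.

\bibitem{GS17}
N.~G. G\"o\u{g}\"u\c{s} and S.~\c{S}ahuto\u{g}lu, \emph{Schatten class Hankel and
$\dbar$-Neumann operators on pseudoconvex domains in $\C^n$}, arXiv:1706.04650.

\bibitem{HormanderBook}
L.~H\"ormander, \emph{An introduction to complex analysis in several variables},
third ed., North-Holland, Amsterdam, 1990.

\bibitem{Luecking92}
D.~H. Luecking, \emph{Characterizations of certain classes of Hankel operators on
the Bergman spaces of the unit disk}, J. Funct. Anal. \textbf{110} (1992),
247--271.

\bibitem{Range84}
R.~M. Range, \emph{The $\dbar$-Neumann operator on the unit ball in $\C^n$}, Math.
Ann. \textbf{266} (1984), 449--456.

\bibitem{S12}
S.~\c{S}ahuto\u{g}lu, \emph{Localization of compactness of Hankel operators on
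pseudoconvex domains}, Illinois J. Math. \textbf{56} (2012), 795--804;
arXiv:1110.1823.

\bibitem{SZ17}
S.~\c{S}ahuto\u{g}lu and Y.~E. Zeytuncu, \emph{On compactness of Hankel and the
$\dbar$-Neumann operators on Hartogs domains in $\C^2$}, J. Geom. Anal.
\textbf{27} (2017), 1274--1285; arXiv:1510.07924.

\bibitem{StraubeBook}
E.~J. Straube, \emph{Lectures on the $L^2$-Sobolev theory of the $\dbar$-Neumann
problem}, ESI Lectures in Mathematics and Physics, European Mathematical Society,
Z\"urich, 2010.

\bibitem{WYZ26}
Q.~Wang, Y.~Yuan, and X.~Zhang, \emph{Analytic discs and compactness of the
$\dbar$-Neumann operator}, arXiv:2609.01561.

\bibitem{Z21}
A.~Zimmer, \emph{Compactness of the $\dbar$-Neumann problem on domains with bounded
intrinsic geometry}, J. Funct. Anal. \textbf{281} (2021).

\bibitem{Z23}
A.~Zimmer, \emph{Hankel operators on domains with bounded intrinsic geometry},
J. Geom. Anal. \textbf{33} (2023).

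\end{thebibliography}

\end{document}
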